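\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\m}{\mathbf m}
\newcommand{\Hs}{\mathbb H}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Hg}{\mathfrak H}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\He}{\operatorname{He}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1}\\}

\begin{document}
\title[All continuous additive functionals of fBm]{Representation and limit theorems for all continuous additive functionals of the fractional Brownian motion}
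\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all the continuous additive functionals of a real fractional Brownian motion $X$, for every Hurst parameter $H\in(0,1)$ and with no integrability or regularity assumption. When $H\le 3/4$, they are exactly the processes
\[
\phi(X_t)-\phi(X_0)+\int_0^t g(X_s)\,ds,
\]
where $\phi$ is continuous and $g$ is a distribution of local Sobolev regularity $-1/(2H)$. When $H>3/4$, finitely many integrals against Hermite processes must be added, and we find the exact regularity of their integrands. The representation is unique. This extends Tanaka's theorem for Brownian motion to a setting with neither the Markov property nor martingales. It follows that every increasing additive functional is a mixture of local times, and that the local time is the only additive functional carried by a level if and only if $H\ge1/3$. We also obtain first and second order functional limit theorems for every compactly supported continuous additive functional.
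\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
Let $B=\{B_t;\,t\ge0\}$ be a fractional Brownian motion (fBm) with Hurst parameter $H\in(0,1)$. An additive functional of $B$ is a process whose increment over a time interval is computed from the path on that interval, by a rule that does not change with time. The basic example is
\begin{equation}\label{eq:occ}
\int_0^t f(B_s)\,ds .
\end{equation}
The long time behavior of \eqref{eq:occ} is well understood. To first order it is a multiple of the local time. Hu, Nualart and Xu \cite{HNX} found a mixed Gaussian second order limit when $H>\frac13$ and $\int f=0$. Jaramillo, Nourdin, Nualart and Peccati \cite{JNNP} treated every $H$: the limit is mixed Gaussian for $H\ge\frac13$, and it is the spatial derivative of the local time for $H<\frac13$. Hong, Liu and Xu \cite{HLX} proved functional versions and covered other Gaussian processes.

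Many additive functionals are not given in the form \eqref{eq:occ}. Examples are limits of crossing counts or of Riemann sums, Hausdorff measures of level sets, and renormalized polynomials in the derivative of the path. For Brownian motion this causes no difficulty, because all additive functionals are known.

\begin{Theorem}[Tanaka \cite{Ta}; It\^o and McKean, see \cite{MT}]\label{thm:tanaka}
Every continuous additive functional of a linear Brownian motion $X$ has the form $\phi(X_t)-\phi(X_0)+\int_0^tf(X_s)dX_s$, with $\phi$ continuous and $f\in L^2_{\loc}(\R)$. Every increasing one is the integral of the local time against a Radon measure.
\end{Theorem}

This result is what makes the Brownian limit theory apply beyond \eqref{eq:occ}; see for instance \cite{Ya}. Its proofs depend on the strong Markov property. To our knowledge, neither of its two assertions was known for any $H\neq\frac12$. In this paper we prove their analogues for all $H\in(0,1)$, and we deduce the limit theorems of \cite{JNNP} for general additive functionals.

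The closest earlier classifications are the following. Dobrushin and Kel'bert \cite{DK} described local additive functionals of Gaussian fields through their Wiener--It\^o expansions. Chevyrev and Ferrucci \cite{CF} classified the square integrable local rough path lifts of fBm, and Han \cite{Han} removed the integrability assumption for H\"older lifts. These lifts depend only on increments. Our functionals may depend on the position of the path in an arbitrary measurable way, and have no prescribed modulus of continuity. In the opposite direction, integrals of distributions along fBm are constructed in the theory of regularization by noise \cite{CG,Le,BLM}. Our theorem identifies exactly which distributions can occur.

The proof has three parts. We first show that local moments are automatically finite. The reason is that a perturbation of the path on a short interval must have a polynomially small effect, since otherwise many independent perturbations would destroy tightness. This replaces the Markov property in an argument of John--Nirenberg type, for which see \cite{SV,BLM}. Next we average out the small scales of the path and use Malliavin calculus to show that the result is the integral of a polynomial in the velocity. Here we borrow from \cite{DK} the idea that additivity forces Wiener kernels to be local. Finally, a comparison of energies scale by scale gives the regularity of the coefficients.

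\subsection{Main results}
Let $X$ be the canonical process on $C(\R_+)$, with shifts $\theta_s$. Let $\Pb_x$ be the law of $x+B$ and set $\m=\int_\R\Pb_x\,dx$. This measure is invariant under the shifts, and we write $\m[\cdot]$ for integrals against it. A \emph{continuous additive functional} (CAF) is a real process $A=\{A_t;\,t\geq0\}$ with continuous paths such that, for all $s,t\ge0$, the following holds $\m$-a.e.:
\[
A_t\text{ equals a Borel function of }X|_{[0,t]},\qquad A_{s+t}=A_s+A_t\circ\theta_s .
\]
Functionals that agree $\m$-a.e.\ are identified. Set
\[
\K=\{0\}\cup\{k\ge2:\ k(1-H)<\tfrac12\},\qquad s_k=\frac{k(1-H)-\frac12}{H},\qquad \bar k=\max(\K\cup\{1\}).
\]
Thus $s_k<0$ for $k\in\K$, $s_0=-\frac1{2H}$, and $\K=\{0\}$ if and only if $H\le\frac34$. We write $\Hs^s$ for the $L^2$ Sobolev space of order $s$ on $\R$, and $\hat f(\xi)=\int e^{-i\xi x}f(x)dx$.

Let $\He_k(z;\sigma^2)$ be the monic Hermite polynomial of degree $k$ for the variance $\sigma^2$. Let $X^\ep$ be a smooth mollification of $X$ at scale $\ep$. For $k\in\K\setminus\{0\}$ the limit
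\begin{equation}\label{eq:hermite}
R^{(k)}_t=\lim_{\ep\to0}\int_0^t\He_k(\dot X^\ep_u;\Var\dot B^\ep_0)\,du
\end{equation}
is the Hermite process of order $k$ \cite{DM,Taq}. Under each $\Pb_x$ the convergence holds in all $L^p$, in the local H\"older norms of order less than $1-k(1-H)$. Put also $R_t^{(0)}=t$ and $R^{(1)}_t=X_t-X_0$. For smooth $f$ and $0\le k\le\bar k$, define
\[
\I^{(k)}_t(f)=\int_0^tf(X_u)\,dR^{(k)}_u .
\]
This is a Young integral for $k\ge2$. For $k=1$ it means $\Phi(X_t)-\Phi(X_0)$, where $\Phi'=f$. All these processes are CAFs. The next lemma, proved in Section \ref{sec:tech}, extends them to distributions.

\begin{Lemma}\label{lem:exist}
Let $k\in\K$ and $\|f\|_{k,\ell}^2=\int|\hat f(\xi)|^2(|\xi|+\ell^{-H})^{2s_k}d\xi$. For every even integer $p\geq2$, every $\ell>0$ and every $f\in C_c^\infty$,
\begin{equation}\label{eq:mom}
\m\big[|\I_\ell^{(k)}(f)|^p\big]\le C_p\,\ell^{H+p(1-H)/2}\,\|f\|_{k,\ell}^p .
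\end{equation}
By continuity and localization, every $g\in\Hs^{s_k}_{\loc}$ defines a CAF $\I^{(k)}(g)$. Its paths are locally H\"older continuous of every order less than $(1-H)/2$.
\end{Lemma}

Our main result says that there are no other examples.

\begin{Theorem}\label{thm:main}
Let $H\in(0,1)$. A process $A$ is a continuous additive functional if and only if there are a continuous function $\phi$ and distributions $g_k\in\Hs^{s_k}_{\loc}$, $k\in\K$, such that
\begin{equation}\label{eq:rep}
A_t=\phi(X_t)-\phi(X_0)+\sum_{k\in\K}\I^{(k)}_t(g_k).
\end{equation}
The $g_k$ are unique, and $\phi$ is unique up to a constant. Moreover, $A$ is constant while $X$ stays in a given open interval if and only if, on that interval, $\phi$ is constant and all the $g_k$ vanish.
\end{Theorem}

For $H=\frac12$, It\^o's formula turns \eqref{eq:rep} into Tanaka's representation. Denote by $L_t(x)$ the local time of $X$.

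\begin{Corollary}\label{cor}
Let $A$ be a continuous additive functional.
\begin{enumerate}
\item[(a)] $A$ is increasing (respectively, of locally bounded variation) if and only if $A_t=\int L_t(x)\mu(dx)$ for a positive (respectively, signed) Radon measure $\mu$, which is then unique.
\item[(b)] $A$ is constant on every interval where $X\ne\lambda$ if and only if it is a linear combination of the derivatives $\partial_\lambda^jL_t(\lambda):=(-1)^j\I_t^{(0)}(\delta_\lambda^{(j)})$ with $j\geq0$ and $H<\frac1{2j+1}$. In particular, for $H\ge\frac13$ it is a multiple of $L_t(\lambda)$.
\end{enumerate}
\end{Corollary}

Say that $A$ has \emph{compact support} if it is constant while $X$ is outside some fixed compact set. The $g_k$ then have compact support, and we set $\mu_0=\langle g_0,1\rangle$ and $\mu_1=\langle g_0,x\rangle$. Let $\mathcal L$ be the local time of $B$, and let $\widetilde W$ be a Brownian motion independent of $B$.

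\begin{Theorem}\label{thm:limit}
Let $A$ be a continuous additive functional with compact support, and set $D_t=A_t-\mu_0L_t(0)$. Suppose that $X=X_0+B$, where $X_0$ has a density and is independent of $B$. As $n\to\infty$, we have $n^{H-1}A_{nt}\to\mu_0\mathcal L_t(0)$ and
\begin{align*}
n^{\frac{H-1}2}D_{nt}&\to\sigma\,\widetilde W_{\mathcal L_t(0)}&&\text{if }H>\tfrac13,\\
(\log n)^{-\frac12}n^{-\frac13}D_{nt}&\to(2/\pi)^{\frac14}\mu_1\,\widetilde W_{\mathcal L_t(0)}&&\text{if }H=\tfrac13,\\
n^{2H-1}D_{nt}&\to\mu_1\,\partial_\lambda\mathcal L_t(0)&&\text{if }H<\tfrac13,
\end{align*}
in law in $C(\R_+)$. In the first case, $\sigma^2=\lim_{t\to\infty}t^{-1}\m[D_t^2]$ exists and is finite.
\end{Theorem}

Section \ref{sec:prelim} sets up a decomposition of fBm into scales. Section \ref{sec:main} proves Theorem \ref{thm:main} and Corollary \ref{cor}, and Section \ref{sec:limit} proves Theorem \ref{thm:limit}. The technical lemmas are proved in Section \ref{sec:tech}, without using the theorems.

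\begin{Remark}
We treat only real valued fBm. In higher dimension line integrals of differential forms appear, and points can be polar. Both would change the statement of Theorem \ref{thm:main}.
\end{Remark}

\section{Preliminaries}\label{sec:prelim}
Constants $c,C$ may change from line to line. We write $O(\delta^\infty)$ for a quantity that is $O(\delta^n)$ for every $n$ as $\delta\to0$.

\subsection{Decomposition into scales}
Let $W$ be a white noise on $\{(b,a)\in\R\times(0,\infty)\}$ under a probability $\Pb$, and let $\Hg$ be the corresponding $L^2$ space. We call $a$ the scale. Fix an even function $0\le\psi\in C_c^\infty(-1,1)$, and let $\psi_a(t)=a^{H-1}\psi(t/a)$. The Gaussian process
\[
B_t=\int\big(\psi_a(t-b)-\psi_a(-b)\big)W(db\,da)
\]
is $H$-self-similar with stationary increments. We normalize $\psi$ so that it is a standard fBm. We identify $\m$ with $dx\otimes\Pb$ through $X=x+B$, and define
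\[
Z^\delta_t=\int_{a\le\delta}\psi_a(t-b)W(db\,da),\qquad Y^\delta=X-Z^\delta,\qquad Z=Z^1,\qquad V^\delta=Z-Z^\delta .
\]
The process $Z^\delta$ is stationary. On an interval $J$ it involves only the noise with $\operatorname{dist}(b,J)<\delta$. The processes $Y^\delta$ and $V^\delta$ are smooth. Under $\m$, the variable $Y_0^\delta$ is Lebesgue distributed and independent of $W$. Let $\G_\delta$ be generated by $Y_0^\delta$ and the noise at scales $a>\delta$. Let $p_\delta$ be the density of $Z_0^\delta$, whose variance is $\tau\delta^{2H}$ for a constant $\tau$. Set $\sigma_\delta^2=\Var\dot Y_0^\delta=\sigma_1^2\delta^{2H-2}$.

A function $w\in\Hg$ supported in $\{a\le\delta\}$ \emph{represents} $v$ if $v(t)=\int\psi_a(t-b)w(b,a)\,db\,da$. Shifting $W$ by $w$ then adds $v$ to $Z^\delta$. With $\mathcal E(w)=e^{W(w)-\|w\|^2/2}$, the Cameron--Martin formula gives
\begin{equation}\label{eq:CM}
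\E\,\Psi(W+w)=\E[\Psi(W)\mathcal E(w)]\le e^{\|w\|^2/2}\,(\E\,\Psi(W)^2)^{1/2}.
\end{equation}
We measure smooth functions with
\[
[y]_{J,\delta}=\max_{i=1,2}\delta^{i-H}\sup_J|y^{(i)}|,\qquad \|y\|_{J,\delta}=\delta^{-H}\sup_J|y|+[y]_{J,\delta}.
\]

\begin{Lemma}\label{lem:CM}
Let $v\in C^2$ be supported in an interval $J$ with $|J|\le\Lambda\delta$. Then $v$ has a representative $w$ supported in $\{a\le\delta,\ \operatorname{dist}(b,J)\le\delta\}$, with $\|w\|\le C_\Lambda\|v\|_{J,\delta}$.
\end{Lemma}

A $C^2$ function on $J$ extends to a compactly supported one of comparable norm. So on compact intervals the laws of all the processes $y+Z^\delta$, $y\in C^2$, are equivalent. They are also equivalent to $\m$, which is a mixture of such laws. Consequently $A_{s,t}(\omega):=A_{t-s}(\omega_{s+\cdot})$ can be evaluated on any of these processes, and is additive and continuous in $(s,t)$. For $J=[s,t]$ we write $A_J=A_{s,t}$, and $\osc_JA$ for the oscillation of $A$ on $J$.

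\subsection{A seminorm controlling the past}
Let $\F_s$ be generated by the noise in $\{a\le1,\ b-a\le s\}$. The process $Z$ is adapted. Set $h_s(u)=\E[Z_{s+u}\,|\,\F_s]$. This function is smooth for $u>0$ and vanishes for $u\ge2$. Only the scales $a\geq u/2$ contribute to it, so
\begin{equation}\label{eq:varh}
\Var(h_s(u)-Z_s)\le Cu^{2H},\qquad \Var h_s^{(i)}(u)\le C_iu^{2H-2i}\quad(i\ge1).
\end{equation}
Let $\gamma=H-\ep_0(1-H)$, where $\ep_0\in(0,H]$ depends only on $H$ and $\psi$ and will be fixed in Section \ref{sec:A1}. For a compact interval $I$, define
\[
N_s=|Z_s|+\sup_{u>0}\max_{i=1,2}u^{i-\gamma}|h_s^{(i)}(u)|,\qquad N_I=\sup_{s\in I}N_s .
\]
This is a seminorm of the noise. We write $N_I(a',a'')$ for its value on the noise with $a'<a\le a''$, and $N_I(w)$ for its value on $w\in\Hg$.

\begin{Lemma}\label{lem:N}
Let $|I|\le3$.
\begin{enumerate}
\item[(i)] $\E N_I(a',a'')\le C(a'')^{(H-\gamma)/2}$ for $0\le a'<a''\le1$, and $N_I(w)\le C\|w\|$. For each $r>0$, $\Pb(N_I(a',\delta)>r)=O(\delta^\infty)$ uniformly in $a'$.
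\item[(ii)] For every $M$ there are $K,c>0$ such that, for $\delta\le\frac12$, $|x|\le M$ and $|J|\le5\delta$,
\[
\Pb\big(\|V^\delta-x\|_{J,\delta}\le K,\ N_I(\delta,1)\le K\big)\ge c\,\delta^H .
\]
\item[(iii)] If $0\le4\delta\le|t-s|\le1$ and $s\neq t$, the density of $(V_s^\delta,V_t^\delta)$ is at most $C|t-s|^{-H}$. Here $V^0=Z$.
\end{enumerate}
\end{Lemma}

\subsection{Local times and averaging}
The fBm has a jointly continuous local time \cite{Be}. It is locally nondeterministic \cite{Pi}: for $u_1<\dots<u_m$, the covariance matrix $\Sigma$ of the increments $B_{u_i}-B_{u_{i-1}}$, $2\le i\le m$, satisfies
\begin{equation}\label{eq:LND}
\det\Sigma\ge c_m\prod_{i=2}^m(u_i-u_{i-1})^{2H}.
\end{equation}
The next lemma computes the effect of averaging out the small scales.

\begin{Lemma}\label{lem:avg}
For $0\le k\le\bar k$, $f\in C_c^\infty$ and $y\in C^2$,
\begin{equation}\label{eq:avg}
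\E\big[\I^{(k)}_{s,t}(f)(y+Z^\delta)\big]=\int_s^t(p_\delta*f)(y_u)\He_k(\dot y_u;\sigma_\delta^2)\,du .
\end{equation}
\end{Lemma}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
Lemma \ref{lem:exist} shows that \eqref{eq:rep} defines a CAF. For the converse, fix a CAF $A$. For $\rho\in C_c^\infty$, set $A^\rho_t(\omega)=\int\rho(x)A_t(\omega-x)\,dx$. We will prove three properties.

\medskip\noindent\textbf{(A1)} For all $M$ and $p$, and every interval $I$ of length one,
\[
\sup_{|x|\le M}\E\big[(\osc_IA(x+Z))^p;\ N_I\le M\big]<\infty .
\]
In particular, $x\mapsto A_t(\omega+x)$ belongs to $L^2_{\loc}$ for a.e.\ $\omega$, so that $A^\rho$ is well defined.

\medskip\noindent\textbf{(A2)} There are distributions $g_0,\dots,g_{\bar k}$ such that, for all $\rho\in C_c^\infty$ and $t\geq0$,
\begin{equation}\label{eq:A2}
A_t^\rho=\sum_{k=0}^{\bar k}\I^{(k)}_t(g_k*\rho)\qquad\m\text{-a.e.}
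\end{equation}

\noindent\textbf{(A3)} If \eqref{eq:A2} holds, then $g_k\in\Hs_{\loc}^{s_k}$ for all $k\in\K$.

\medskip
We first deduce the theorem and its corollary from these properties.

\medskip\noindent\emph{Existence of the representation.}
By approximation, $\I^{(k)}(g)^\rho=\I^{(k)}(g*\rho)$ for $g\in\Hs^{s_k}_{\loc}$. After subtracting $\sum_{k\in\K}\I^{(k)}(g_k)$ from $A$, we may therefore assume that only $g_1$ appears in \eqref{eq:A2}. Let $\phi$ be a primitive of $g_1$. For a.e.\ $\omega$, the distribution $\phi(\omega_t+\cdot)-\phi(\omega_0+\cdot)$ equals the function $x\mapsto A_t(\omega+x)$. Hence $\phi(z+\cdot)-\phi\in L^2_{\loc}$ for a.e.\ $z$. On a given bounded interval, these $L^2$ norms are bounded for $z$ in a set of positive measure. By Steinhaus' theorem on difference sets, they are then bounded for all $z$ near $0$, on a slightly smaller interval. Averaging in $z$ against a mollifier shows that $\phi\in L^2_{\loc}$. Thus $A_t=\phi(X_t)-\phi(X_0)$ a.e., for each $t$.

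It remains to see that $\phi$ has a continuous version. By Fubini's theorem we can fix a path $\omega$, with jointly continuous local time $L$, such that for a.e.\ $x$ the function $t\mapsto\phi(x+\omega_t)$ agrees a.e.\ with a continuous function $\Phi_x$. Given $x_0$, choose such an $x$ with $L_1(x_0-x)>0$. There are arbitrarily short intervals $J\subset[0,1]$ on which the local time at $x_0-x$ increases. The occupation density of $\omega|_J$ is then positive near $x_0-x$. So the essential oscillation of $\phi$ near $x_0$ is at most $\osc_J\Phi_x$, which is arbitrarily small. As $x_0$ is arbitrary, $\phi$ has a continuous version.

\medskip\noindent\emph{Uniqueness and localization.}
If \eqref{eq:rep} holds, then so does \eqref{eq:A2}, with $g_1=\phi'$. Let $U$ be an open interval, and let $k$ be the largest index such that $g_k*\rho$ does not vanish identically on $U$. By scaling, for $x\in U$,
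\begin{equation}\label{eq:blow}
\ell^{k(1-H)-1}A^\rho_\ell\to(g_k*\rho)(x)R_1^{(k)}\qquad\text{in law under $\Pb_x$, as }\ell\to0 .
\end{equation}
So $A^\rho$ is not constant while $X$ is in $U$. Taking $\rho$ with small support proves uniqueness and the direct implication in the last assertion of the theorem. The reverse implication is part of the construction in Lemma \ref{lem:exist}.

\begin{proof}[Proof of Corollary \ref{cor}]
(a) If $A$ is increasing and $\rho\ge0$, then $A^\rho\ge0$. For $k\ge1$, the variable $R^{(k)}_1$ takes both signs. So \eqref{eq:blow} forces $g_k*\rho=0$ for $k\ge1$, and then $g_0*\rho\ge0$. Hence $\phi$ is constant and $g_0$ is a positive Radon measure $\mu$. Conversely, every Radon measure belongs to $\Hs^{s_0}_{\loc}$, because $s_0<-\frac12$. The continuity of $L$ gives $\I^{(0)}_t(\mu)=\int L_t(x)\mu(dx)$. If $A$ has locally bounded variation, its total variation is an increasing CAF, so $A$ is a difference of increasing CAFs.

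(b) By Theorem \ref{thm:main}, the condition means that $\phi$ is constant and that every $g_k$ is supported in $\{\lambda\}$. Now $\delta_\lambda^{(j)}\in\Hs^s$ if and only if $s<-\frac12-j$, and $s_k>-\frac12$ for $k\ge2$. The result follows.
\end{proof}

\subsection{Proof of (A1)}\label{sec:A1}
We use the following construction here and in Section \ref{sec:A3}. For $J=[t,t+\delta]$, let $J^*=[t-2\delta,t+3\delta]$. Let $\widehat Z^\delta$ be obtained from $Z^\delta$ by resampling the noise in the box $[t-\delta,t+2\delta]\times(0,\delta]$. Then $\widehat Z^\delta=Z^\delta$ outside $J^*$. Set
\[
\Delta_J(y)=A_{J^*}(y+Z^\delta)-A_{J^*}(y+\widehat Z^\delta).
\]
Take translates $J_i=[t_i,t_i+\delta]$ spaced by $7\delta$, with $J_i^*\subset[0,1]$. Their number is of order $\delta^{-1}$. Let $\widehat Z$ be obtained from $Z$ by resampling all the corresponding boxes. Additivity gives
\begin{equation}\label{eq:resample}
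A_1(x+Z)-A_1(x+\widehat Z)=\sum_i\Delta_{J_i}(x+V^\delta).
\end{equation}
Given the noise at scales larger than $\delta$, the summands are independent and symmetric.

\step{I}
Let $\alpha=(1-H)/7$. We show that there is $C_0$ such that, for every $M$,
\begin{equation}\label{eq:infl}
\Pb\big(|A_{J^*}(y+v+Z^\delta)-A_{J^*}(y+Z^\delta)|>2\delta^\alpha\big)\le C_M\,\delta^\alpha\,e^{C_0([y]^2_{J^*,\delta}+\|v\|^2_{J,\delta})}
\end{equation}
whenever $\delta\le1$, $|y_t|\le M$ and $v\in C^2$ is supported in $J$.

Put $\mathfrak q(y)=\Pb(|\Delta_J(y)|>\delta^\alpha)$. We claim that $\mathfrak q(x)\le\delta^{2\alpha}$ for all constants $|x|\le M$, if $\delta$ is small. Take $K$ from Lemma \ref{lem:N}(ii), and call $i$ good if $\|V^\delta-x\|_{J_i^*,\delta}\le K$. Let $\mathcal N$ be the number of good indices. Parts (ii) and (iii) of that lemma give
\[
\E\mathcal N\ge c\delta^{H-1},\qquad \E\mathcal N^2\le C\delta^{H-1}+C\delta^{2H}\sum_{i\ne j}|t_i-t_j|^{-H}\le C\delta^{2H-2}.
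\]
By the Paley--Zygmund inequality, $\mathcal N\ge c\delta^{H-1}$ with probability at least $c$. By Lemma \ref{lem:CM} and \eqref{eq:CM}, each good index satisfies $|\Delta_{J_i}(V^\delta)|>\delta^\alpha$ with conditional probability at least $c\,\mathfrak q(x)^2$.

Suppose that $\mathfrak q(x)>\delta^{2\alpha}$. Then, with probability bounded below, at least $c\delta^{H-1+4\alpha}=c\delta^{-3\alpha}$ of the variables $|\Delta_{J_i}(V^\delta)|$ exceed $\delta^\alpha$. Their squares then sum to at least $c\delta^{-\alpha}$. Given the moduli, the signs are independent and uniform. So the Paley--Zygmund inequality gives
\[
\Pb\big(|A_1(Z)-A_1(\widehat Z)|\ge c\delta^{-\alpha/2}\big)\ge c .
\]
This is impossible for small $\delta$, since both variables have the law of $A_1(Z)$. The claim follows.

Now let $x=y_t$. Shift the noises of both $Z^\delta$ and $\widehat Z^\delta$ so as to add $y-x$ on $J^*$. By Lemma \ref{lem:CM}, $v$ has a representative inside the resampled box, so we can also add $v$ to $Z^\delta$ without changing $\widehat Z^\delta$. Then \eqref{eq:CM} yields
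\[
\Pb\big(|A_{J^*}(y+v+Z^\delta)-A_{J^*}(y+\widehat Z^\delta)|>\delta^\alpha\big)\le e^{C_0([y]^2_{J^*,\delta}+\|v\|^2_{J,\delta})}\mathfrak q(x)^{1/2}.
\]
Combining this with the same bound for $v=0$ proves \eqref{eq:infl}.

\step{II}
We show that the influence of the past on $A$ passes essentially through the present position. On $\R_+$ write $Z=h+\bar Z$, where $h=h_0$ and $\bar Z$ is independent of $\F_0$. Let $\tilde h$ be a copy of $h$, conditionally independent of $h$ given the common value $Z_0$, with $(h,\tilde h)$ independent of $\bar Z$. Set $\tilde Z=\tilde h+\bar Z$, and let $\tilde N_0$ be the value of $N_0$ for $\tilde h$. We claim that for every $M$ there is $K_1$ with
\begin{equation}\label{eq:compare}
\Pb\big(|A_3(Z)-A_3(\tilde Z)|>K_1\ \big|\ h,\tilde h\big)\le\tfrac1{16}\qquad\text{a.s.\ on }\{N_0\le M,\ \tilde N_0\le M\}.
\end{equation}

Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $\ell=2^{-j}$, define
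\[
\Xi^j=\tilde Z+\chi(\cdot/\ell)(h-\tilde h),\qquad S_j=A_{\ell,3}(\Xi^j)-A_{\ell,3}(\tilde Z).
\]
If $\delta\le\ell/16$, then on $[\ell/4,3]$ we have $\bar Z=Z^\delta+\bar V^\delta$. Here $\bar V^\delta$ is a smooth centered Gaussian process, and $Z^\delta$, $\bar V^\delta$ and $(h,\tilde h)$ are independent on this interval. For $|J|\le C\delta$, the variables $[\bar V^\delta]_{J,\delta}$ have Gaussian tails, uniformly in $\delta$.

Since $\Xi^j=Z$ on $[2\ell,3]$, we have $S_j=A_{\ell,2\ell}(\Xi^j)+A_{2\ell,3}(Z)-A_{\ell,3}(\tilde Z)$. By continuity, $A_{\ell,2\ell}(Z)\to0$ in probability. The difference $\Xi^j-Z$ is a function of $(h,\tilde h)$, and $\|\Xi^j-Z\|_{[\ell,2\ell],\ell}$ is bounded in probability by \eqref{eq:varh}. So \eqref{eq:CM}, applied to $Z^{\ell/16}$, shows that $A_{\ell,2\ell}(\Xi^j)\to0$ in probability as well. Therefore
\begin{equation}\label{eq:Sj}
S_j\to A_3(Z)-A_3(\tilde Z)\qquad\text{in probability.}
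\end{equation}

Now freeze $h,\tilde h$ with $N_0,\tilde N_0\le M$, and let $j$ be large. The function $v=\Xi^{j+1}-\Xi^j$ is supported in $[\ell/2,2\ell]$ and satisfies $|v^{(i)}|\le CM\ell^{\gamma-i}$ for $i\le2$. Also, $S_{j+1}-S_j$ is the change of $A_{\ell/4,3}$ when $v$ is added to $\Xi^j$. Take $\delta=\ell^{1+\ep_0}$. The definition of $\gamma$ gives
\[
\delta^{i-H}\ell^{\gamma-i}\le1\quad(i=1,2),\qquad \delta^{-H}\ell^\gamma=\ell^{-\ep_0}.
\]
Write $v$ as a sum of $\lceil\ell^{-\ep_0}\rceil$ equal parts. Split each part with a smooth partition of unity at scale $\delta$. This produces at most $C\ell^{-2\ep_0}$ pieces, each supported in an interval $J$ of length $\delta$ and of norm $\|\cdot\|_{J,\delta}\le CM$.

Add the pieces one at a time, from left to right within each part. At each stage the path on $J^*$ has the form $y+\bar V^\delta+Z^\delta$, where $y$ is deterministic and $\sup|y|+[y]_{J^*,\delta}\le CM$. At the left endpoint of $J$, we have $|\bar V^\delta|\le1$ except with probability $O(\ell^\infty)$. Apply \eqref{eq:infl} given $\bar V^\delta$, and use $\min(1,z)\le z^\vartheta$ with a small $\vartheta>0$ to integrate over $\bar V^\delta$. Each piece then changes $A$ by more than $2\delta^\alpha$ with probability at most $C_M\delta^{\alpha'}$. The exponent $\alpha'\in(0,\alpha]$ depends only on $H$ and $\psi$. We fix $\ep_0=\min(\alpha'/4,H)$ and obtain
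\[
\Pb\big(|S_{j+1}-S_j|>C\ell^{\alpha/2}\ \big|\ h,\tilde h\big)\le C_M\,\ell^{\alpha'/2}.
\]
Both bounds are summable in $j$. For fixed $j$, \eqref{eq:CM} shows that $S_j$ is conditionally tight, uniformly over the frozen $h,\tilde h$. Together with \eqref{eq:Sj}, this proves \eqref{eq:compare}.

\step{III}
We show that for every $M$ there is $K$ such that, for each $s\in[0,1]$,
\begin{equation}\label{eq:BMO}
\Pb\big(|A_{s,4}(Z)|>K\ \big|\ \F_s\big)\le\tfrac14\qquad\text{a.s.\ on }\{N_s\le M\}.
\end{equation}
Let $\mathcal S\subset[-M,M]$ have positive measure. Lemma \ref{lem:N}(iii) and the second moment method show that $Z_{i/n}\in\mathcal S$ for some $1\le i\le n$ with probability at least $c_1$, once $n$ is large. The constant $c_1>0$ depends on $M$ but not on $\mathcal S$. Choose $M_1\ge M$ with $\Pb(N_{[0,1]}>M_1)\le c_1/2$, and take $K_1$ from \eqref{eq:compare} with $M_1$ in place of $M$. Set $\pi_K=\Pb(|A_3(Z)|>K\,|\,\F_0)$, which is a function of $h$, and
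\[
\mathcal S=\big\{x\in[-M,M]:\ \Pb\big(\pi_{K+K_1}>\tfrac18,\ N_0\le M\ \big|\ Z_0=x\big)>0\big\}.
\]
By \eqref{eq:compare} and the conditional independence of $h$ and $\tilde h$, we have $\pi_K>\frac1{16}$ a.s.\ on $\{Z_0\in\mathcal S,\ N_0\le M_1\}$. By stationarity, the same holds at every fixed time.

If $\mathcal S$ has positive measure, stop at the first time $i/n\le1$ at which $Z_{i/n}\in\mathcal S$ and $N_{i/n}\le M_1$. This gives $\Pb(\osc_{[0,4]}A(Z)>K)\ge c_1/32$, which is false for large $K$. So for large $K$ the set $\mathcal S$ is null, that is, $\pi_{K+K_1}\le\frac18$ a.s.\ on $\{N_0\le M\}$. Finally, $A_{s,4}=A_{s,s+3}+A_{s+3,4}$. The last term is independent of $\F_s$ and bounded by $\osc_{[3,4]}A$. Enlarging $K$ gives \eqref{eq:BMO}.

\step{IV}
Fix a finite grid in $[0,1]$. Let $T_0=0$, and let $T_{i+1}$ be the first grid time $t>T_i$ with $|A_{T_i,t}(Z)|>2K$, or $\infty$ if there is none. Let $G_i=\{T_i\le1,\ N_{T_j}\le M\text{ for all }j\le i\}$. By \eqref{eq:BMO},
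\[
\tfrac34\Pb(G_{i+1})\le\Pb\big(G_{i+1},\,|A_{T_{i+1},4}|\le K\big)\le\Pb\big(G_i,\,|A_{T_i,4}|>K\big)\le\tfrac14\Pb(G_i).
\]
Refining the grid and using continuity, we get
\[
\Pb\Big(\sup_{t\le1}|A_t(Z)|>3Ki,\ N_{[0,1]}\le M\Big)\le3^{-i}.
\]
This proves (A1) for $x=0$. For $|x|\le M$, apply \eqref{eq:CM} and the bound $N_I(w)\le C\|w\|$. \qed

\medskip
We record a consequence. Let $|I|=1$, $J\subset I$, $|J|\le\delta\le\frac12$ and $\sup_J|y|+[y]_{J,\delta}\le M$. Then
\begin{equation}\label{eq:L2}
\E\big[(\osc_JA(y+Z^\delta))^2;\ N_I(0,\delta)\le M\big]\le C_M\,\delta^{-1}.
\end{equation}
Indeed, by Lemma \ref{lem:N}(ii), with probability at least $c\delta^H$ both $\|V^\delta-y\|_{J,\delta}$ and $N_I(\delta,1)$ are bounded by a constant. On that event, \eqref{eq:CM} bounds the square of the left side of \eqref{eq:L2} by a constant times the conditional expectation of $(\osc_JA(Z))^4\one_{\{N_I\le M'\}}$ given the scales above $\delta$, where $M'$ depends only on $M$. It remains to integrate over the event and use (A1).

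\subsection{Proof of (A2)}
Here $\delta$ is small and dyadic. Since $A$ can grow arbitrarily fast in space, we average over $Z^\delta$ with a smooth cutoff, as is customary in quasi-sure analysis.

\step{I}
Let $I_r=[r,r+1]$. Let $W^\delta$ be the noise at scales $a\le\delta$, and let $W'$ be an independent copy of it. Define
\[
\Pi_r=\Pb\big(N_{I_r}(W^\delta+W')\le1\ \big|\ W^\delta\big),\qquad \Theta_r^\delta=\chi(\Pi_r),
\]
where $\chi$ is smooth, $0\le\chi\le1$, $\chi=0$ on $[0,\frac13]$ and $\chi=1$ on $[\frac23,1]$. Apply the identity in \eqref{eq:CM} to $W'$. It shows that $\Pi_r$ is smooth along $\Hg$, and that its $n$-th Malliavin derivative has norm at most $\sqrt{n!}$. So $\Theta_r^\delta$ has bounded derivatives of all orders, uniformly in $\delta$. By Lemma \ref{lem:N}(i), $\Theta_r^\delta=1$ when $N_{I_r}(0,\delta)\le\frac12$. Likewise, $\Theta_r^\delta$ and its derivatives vanish when $N_{I_r}(0,\delta)\ge2$.

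Fix $0\le\kappa\in C_c^\infty(0,1)$ with integral one. Put $U^r_{s,t}=\int_s^t\kappa(u-r)\,dA_u$, defined by integration by parts. For smooth $y$, set
\[
\Gamma^\delta_{s,t}(y)=\int_\R\E\big[\Theta^\delta_r\,U^r_{s,t}(y+Z^\delta)\big]\,dr .
\]
This is finite by \eqref{eq:L2}. It is additive in $[s,t]$, depends only on $y|_{[s,t]}$, and commutes with time shifts.

Let $\Hc$ be the Cameron--Martin space of $Z^\delta$, normed by the least norm of a representative. The spectral density of $Z^\delta$ is a multiple of $\int_0^\delta a^{2H}|\hat\psi(a\eta)|^2da$. For fixed $\delta$ this is comparable to $(1+|\eta|)^{-1-2H}$, so $\Hc=\Hs^{H+1/2}$. If $w$ represents $v\in C_c^\infty$, then
\begin{equation}\label{eq:shift}
\Gamma^\delta_{s,t}(y+v)=\int_\R\E\big[U^r_{s,t}(y+Z^\delta)\,\Theta_r^\delta(W-w)\,\mathcal E(w)\big]\,dr .
\end{equation}
The weight vanishes unless $N_{I_r}(0,\delta)\le2+C\|w\|$. By \eqref{eq:L2}, we may therefore differentiate in $v$. For a constant path $x$ and $t-s\le1$, Taylor's formula of order $m$ holds with remainder $O(\|v\|_\Hc^{m+1})$, uniformly for $\|v\|_\Hc\le1$ and bounded $x$. The derivatives are
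\[
D^n\Gamma^\delta_{s,t}(x)[v_1,\dots,v_n]=\int_\R\E\big[U^r_{s,t}(x+Z^\delta)\operatorname{div}^n(\Theta^\delta_r\,w_1\otimes\dots\otimes w_n)\big]dr,
\]
where $w_i$ is the minimal representative of $v_i$ and $\operatorname{div}^n$ is the multiple Skorohod integral. Meyer's inequalities \cite[Section 1.5]{Nu} give $\|\operatorname{div}^n(\Theta_r^\delta f)\|_{L^2}\le C_n\|f\|_{\Hg^{\otimes n}}$ for deterministic $f$. Hence
\begin{equation}\label{eq:HS}
\big|D^n\Gamma^\delta_{s,t}(x)[f]\big|\le C\|f\|_{\Hc^{\otimes n}},\qquad t-s\le1,\quad|x|\le M .
\end{equation}
The constant depends only on $n,M,\delta$. It is at most $C_{n,M}\delta^{-1}$ when $t-s\le\delta$.

\step{II}
We show that for all smooth $y$,
\begin{equation}\label{eq:lagr}
\Gamma_{s,t}^\delta(y)=\int_s^tF_\delta(y_u,\dot y_u)\,du,\qquad F_\delta(x,z)=\sum_{k=0}^{\bar k}c_{k,\delta}(x)\He_k(z;\sigma_\delta^2).
\end{equation}
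The $c_{k,\delta}$ will be continuous and bounded on $[-M,M]$ by $C_M\delta^{-C}$.

Fix $x$ and $n\ge1$. By \eqref{eq:HS}, $D^n\Gamma^\delta_{0,t}(x)$ is a symmetric distribution on $\R^n$, and it is supported in $[0,t]^n$. For $\eta\in\mathbb C^n$, let $\mathsf T_t(\eta)$ be its value on $e^{i\eta\cdot u}$, and write $\bar\eta=\eta_1+\dots+\eta_n$. Additivity gives $\mathsf T_{s+t}=\mathsf T_s+e^{is\bar\eta}\mathsf T_t$. Exchanging $s$ and $t$, we find an entire function $Q$ such that
\[
\mathsf T_t(\eta)=Q(\eta)\int_0^te^{iu\bar\eta}\,du\qquad\text{for all }t.
\]
Take $t=(2n(1+|\eta|))^{-1}$, and cut off the exponentials smoothly at scale $t$. Then \eqref{eq:HS} shows that $Q$ has polynomial growth on $\mathbb C^n$. So $Q$ is a symmetric polynomial.

Write \eqref{eq:HS} in Fourier variables and average over $t\in[0,1]$. This gives
\begin{equation}\label{eq:power}
\int_{\R^n}\frac{|Q(\eta)|^2}{(1+|\bar\eta|)^2}\prod_{j=1}^n(1+|\eta_j|)^{-1-2H}\,d\eta<\infty .
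\end{equation}
By Fubini's theorem, the degree of $Q$ in each variable is less than $1+H$, hence at most one. Therefore $Q=\sum_{k=0}^nq_{n,k}(x)e_k(i\eta)$, where the $e_k$ are the elementary symmetric polynomials. Equivalently,
\begin{equation}\label{eq:kernel}
D^n\Gamma^\delta_{s,t}(x)[v,\dots,v]=\sum_{k=0}^n\binom nk q_{n,k}(x)\int_s^tv_u^{n-k}\dot v_u^k\,du .
\end{equation}
Suppose that $n\ge2$ and $q_{n,n}(x)\ne0$. For large $\lambda$, the region where $\eta_1,\dots,\eta_{n-1}\in[\lambda,2\lambda]$ and $|\bar\eta|\le1$ contributes at least $c\lambda^{2n(1-H)-1}$ to \eqref{eq:power}. Summing over dyadic $\lambda$ forces $n(1-H)<\frac12$. Thus $q_{n,n}=0$ for $n>\bar k$.

For $n=0$, additivity and boundedness give $\Gamma^\delta_{s,t}(x)=q_{0,0}(x)(t-s)$. Apply \eqref{eq:kernel} on $[0,\delta]$ to $v_u=e^{ju/\delta}$, for $j=0,\dots,n$. Solving the resulting Vandermonde system shows that the $q_{n,k}$ are continuous in $x$. By \eqref{eq:HS}, they are locally bounded by a power of $\delta^{-1}$.

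Now let $y$ be smooth. On $[t,t+\ep]$ we have $y=y_t+v$, where $v$ is $y-y_t$ cut off at scale $\ep$. Lemma \ref{lem:CM}, applied at scale $\ep$, gives $\|v\|_\Hc=O(\ep^{1-H})$. Use Taylor's formula of an order $m\geq\bar k$ with $(m+1)(1-H)>1$. The terms of \eqref{eq:kernel} with $k<n$ are $O(\ep^2)$, so
\[
\Gamma^\delta_{t,t+\ep}(y)=\ep\sum_{n=0}^{\bar k}\frac{q_{n,n}(y_t)}{n!}\,\dot y_t^{\,n}+o(\ep),
\]
locally uniformly in $t$. Summing over a partition and passing to the Hermite basis proves \eqref{eq:lagr}.

\step{III}
We show that there are distributions $g_k$ such that
\begin{equation}\label{eq:conv}
\langle c_{k,\delta}-g_k,\rho\rangle=O(\delta^{2H}),
\end{equation}
uniformly for $\rho$ in bounded subsets of $C_c^\infty$.

Let $\zeta=Z^{2\delta}-Z^\delta$ and $G=\{N_{[-1,2]}(\delta,2\delta)\le1\}$. Take $y_u=x+zu$ with $|x|\le M$ and $z\in[1,2]$, and let $t\le\delta$. Both $\Theta_r^{2\delta}$ and $\one_G\Theta_r^\delta$ vanish unless $N_{I_r}(0,2\delta)\le3$. Both equal one outside an event of probability $O(\delta^\infty)$. So \eqref{eq:L2} gives
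\[
\Gamma^{2\delta}_{0,t}(y)=\E\big[\one_G\,\Gamma^\delta_{0,t}(y+\zeta)\big]+O(\delta^\infty).
\]
Let $\chi_M\in C_c^\infty$ equal one on $[-M-3,M+3]$. On $G$ we can replace $F_\delta$ by $\chi_MF_\delta$ in \eqref{eq:lagr}. We can then remove $\one_G$ at a cost $O(\delta^\infty)$. The variables $\zeta_u$ and $\dot\zeta_u$ are independent, and $\E\He_k(z+\dot\zeta_u;\sigma_\delta^2)=\He_k(z;\sigma_{2\delta}^2)$. Let $\bar p_\delta$ be the density of $\zeta_0$ and put $r_k=c_{k,2\delta}-\bar p_\delta*(\chi_Mc_{k,\delta})$. We obtain
\[
\sum_{k=0}^{\bar k}\He_k(z;\sigma^2_{2\delta})\int_x^{x+zt}r_k(x')\,dx'=O(\delta^\infty).
\]
By concatenation, the same holds for the integrals over any subinterval of $[-M,M]$. Interpolating in $z$, we see that each of these integrals of $r_k$ is $O(\delta^\infty)$. So $\langle r_k,\rho\rangle=O(\delta^\infty)$ for $\rho$ supported in $[-M,M]$.

Now expand $\bar p_\delta*\rho$ by Taylor's formula and use the polynomial bound on $c_{k,\delta}$. For a large fixed $m$,
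\[
\langle c_{k,2\delta}-c_{k,\delta},\rho\rangle=\sum_{i=1}^m\frac{(\Var\zeta_0)^i}{2^i\,i!}\langle c_{k,\delta},\rho^{(2i)}\rangle+O(\delta^{2H}).
\]
Here $\Var\zeta_0=C\delta^{2H}$. Hence a bound $\langle c_{k,\delta},\rho\rangle=O(\delta^{-\beta})$, valid for all $\rho$, implies the same bound with $\beta$ replaced by $\max(\beta-H,0)$. After finitely many iterations we reach $\beta=0$. The differences above are then $O(\delta^{2H})$, which proves \eqref{eq:conv}.

\step{IV}
Let $t\le1$ and $I=[-1,2]$. On the event $\{N_I(\delta,1)\le M\}$, the variable $\Gamma^\delta_{0,t}(x+V^\delta)$ is the conditional expectation, given the scales above $\delta$, of
\[
\int_\R\Theta_r^\delta\,\one_{\{N_{I_r}\le M+2\}}\,U^r_{0,t}(x+Z)\,dr .
\]
By (A1) and martingale convergence, this conditional expectation converges in $L^2$, boundedly for $x$ in compact sets. The limit equals $A_t(x+Z)$ on $\{N_I\le M+2\}$. Integrating in $x$ and letting $M\to\infty$, we get
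\[
A^\rho_t(Z)=\lim_{\delta\to0}\sum_{k=0}^{\bar k}\int_0^t(c_{k,\delta}*\rho)(V^\delta_u)\He_k(\dot V^\delta_u;\sigma_\delta^2)\,du\qquad\text{in probability.}
\]
The term $k=1$ is the increment of a primitive of $c_{1,\delta}*\rho$, so it converges to $\I_t^{(1)}(g_1*\rho)(Z)$.

For $k\in\K$, take $f_k\in C_c^\infty$ equal to $g_k*\rho$ on $[-M-1,M+1]$. By \eqref{eq:conv}, $c_{k,\delta}*\rho=p_\delta*f_k+O(\delta^{2H})$ on $[-M,M]$. The Hermite factor has $L^1$ norm $O(\delta^{-k(1-H)})$, and $k(1-H)<2H$, so this error is negligible. By \eqref{eq:avg}, what remains is the conditional expectation of $\I_t^{(k)}(f_k)(Z)$ given the scales above $\delta$. It converges to $\I_t^{(k)}(f_k)(Z)$. Letting $M\to\infty$ proves \eqref{eq:A2} for $t\le1$, and additivity gives it for all $t$. \qed

\subsection{Proof of (A3)}\label{sec:A3}
Let $\rho$ be the derivative of a nonzero bump function $\rho_0\geq0$ supported in $[-1,1]$. For $\delta=2^{-j}$, put $\rho_j=\delta^{-H}\rho(\delta^{-H}\cdot)$. Then $\sum_j|\hat\rho_j|^2$ is bounded. Plancherel's theorem in $x$ and (A1) give, for every $M$,
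\begin{equation}\label{eq:LP}
\sum_j\int_{-M}^M\E\big[|A_1^{\rho_j}(x+Z)|^2;\ N_{[0,1]}\le M\big]\,dx<\infty .
\end{equation}
We will bound each term from below.

Choose $K$ such that $\Pb([V^\delta]_{J^*,\delta}\le K,\ N_{[0,1]}(\delta,1)\le K)\ge\frac12$ for all $\delta$. Fix $M$, and let $\chi\in C_c^\infty$ equal one on $[-M-2K-3,M+2K+3]$. Define
\[
A^j=\sum_{k=0}^{\bar k}\I^{(k)}\big((\chi g_k)*\rho_j\big),\qquad c_k^j=p_\delta*\rho_j*(\chi g_k),\qquad F^j(x,z)=\sum_{k=0}^{\bar k}c_k^j(x)\He_k(z;\sigma_\delta^2).
\]
Let $\Delta^j_J$ be the variable $\Delta_J$ built from $A^j$. By \eqref{eq:avg}, for $v$ supported in $J$,
\[
\int_{J}\big(F^j(x+\lambda v,\lambda\dot v)-F^j(x,0)\big)du=\E\big[A^j_{J^*}(x+\lambda v+Z^\delta)-A^j_{J^*}(x+\widehat Z^\delta)\big].
\]
Suppose that $\|y-x\|_{J^*,\delta}\le6K$ and $\|v\|_{J,\delta}\le C$. As in the proof of \eqref{eq:infl}, the right side equals $\E[\Delta^j_J(y)\mathcal E(w_0+\lambda w_1)]$, with $w_0,w_1$ of bounded norm. Its derivatives in $\lambda$ at $0$ are therefore bounded by $C\|\Delta_J^j(y)\|_{L^2}$.

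Take $v=\delta^Hv_0((\cdot-t)/\delta)$ with $v_0\in C_c^\infty(0,1)$. The $n$-th derivative of the left side is
\[
\sum_{k=0}^n\binom nk\delta^{1+nH-k}\,\partial_x^{n-k}\partial_z^kF^j(x,0)\int v_0^{n-k}\dot v_0^k\,du .
\]
Replacing $v_0$ by $v_0(m\,\cdot)$ multiplies the $k$-th integral by $m^{k-1}$. Taking $m=1,\dots,n+1$ thus separates the terms. We can choose $v_0$ with $\int v_0\neq0$, and for each $n\ge2$ we can choose it with $\int\dot v_0^n\ne0$. Moreover, the numbers $\sigma_\delta^n\partial_z^nF^j(x,0)$, $n\ge2$, are related to the numbers $\sigma_\delta^kc_k^j(x)$, $k\ge2$, by a fixed invertible triangular matrix. We conclude that
\begin{equation}\label{eq:energy}
\mathcal D_j(x):=\delta^{2+2H}|\partial_xF^j(x,0)|^2+\sum_{k=2}^{\bar k}\delta^{2-2k(1-H)}|c_k^j(x)|^2\le C\,\E\big[\Delta_J^j(y)^2\big].
\end{equation}

Apply \eqref{eq:resample} to $A^j$, with starting point $x'$. The summands are conditionally orthogonal. Use \eqref{eq:energy} with $y=x'+V^\delta$ and $x=x'+V^\delta_{t_i}$ for each index with $[V^\delta]_{J_i^*,\delta}\le K$. Then integrate over $|x'|\le M+K$ and over the event $\{N_{[0,1]}(\delta,1)\le K\}$, on which $|V_{t_i}^\delta|\le K$. This yields
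\[
\delta^{-1}\int_{-M}^M\mathcal D_j(x)\,dx\le C\int_{-M-K}^{M+K}\E\big[|A^j_1(x'+Z)|^2;\ N_{[0,1]}(\delta,1)\le K\big]\,dx'.
\]
If also $N_{[0,1]}(0,\delta)\le1$, then $N_{[0,1]}\le K+1$ and $A^j_1(x'+Z)=A_1^{\rho_j}(x'+Z)$. The complementary event has probability $O(\delta^\infty)$. It contributes $O(\delta^\infty)$, because Young's estimate gives $\|A^j_1(x'+Z)\|_{L^4}\le C\delta^{-C}$. By \eqref{eq:LP}, we obtain
\[
\sum_j2^j\int_{-M}^M\mathcal D_j(x)\,dx<\infty .
\]
Since $1-2k(1-H)=-2Hs_k$, Lemma \ref{lem:LP} with $\varphi=p_1*\rho$ gives $g_k\in\Hs^{s_k}_{\loc}$ for $k\ge2$.

We may now subtract these terms from $A$ and repeat the argument. Then $F^j(x,0)=c_0^j(x)$, and the first term of $\mathcal D_j$ gives $\sum_j2^{-j}\|2^{-jH}\partial_xc_0^j\|^2_{L^2(-M,M)}<\infty$. Lemma \ref{lem:LP} with $\varphi=p_1*\rho'$ gives $g_0\in\Hs^{s_0}_{\loc}$. This proves (A3) and completes the proof of Theorem \ref{thm:main}. \qed

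\section{Proof of Theorem \ref{thm:limit}}\label{sec:limit}
By Theorem \ref{thm:main}, $\phi$ is bounded. It contributes nothing to the limits, and only $O(1+t^H)$ to the second moment under $\m$. So we may assume that $D=\sum_{k\in\K}\I^{(k)}(f_k)$, where $f_0=g_0-\mu_0\delta_0$ and $f_k=g_k$ for $k\ge2$. Near the origin, $\hat f_0(\xi)=-i\mu_1\xi+O(\xi^2)$. By scaling, $n^{H-1}L_{nt}(0)\to\mathcal L_t(0)$ in law. The first order limit therefore follows from the second order ones.

Let $\Psi\ge0$ depend only on $X_s$ and on the noise in $\{b+a>s\}$. The term $Z_0^{s/2}$ in $B_s$ is independent of that noise, so the conditional density of $X_s$ under $\Pb_x$ is at most $Cs^{-H}$. Hence
\begin{equation}\label{eq:dom}
\E_x\Psi\le Cs^{-H}\m[\Psi].
\end{equation}
Split $[s,t]$ into dyadic pieces accumulating at $s$, and apply \eqref{eq:dom} and \eqref{eq:mom} to each piece. Uniformly in $x$,
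\begin{equation}\label{eq:momx}
\E_x|\I^{(k)}_{s,t}(f)|^p\le C_p(t-s)^{p(1-H)/2}\|f\|^p_{k,t-s}.
\end{equation}
In particular, the processes $n^{(H-1)/2}\I^{(k)}_{nt}(f)$ are tight whenever
\[
\|f\|_{k,\infty}^2:=\int|\hat f(\xi)|^2|\xi|^{2s_k}d\xi<\infty .
\]

\medskip\noindent\emph{Case $H<\frac13$.}
Under $\Pb_x$, the process $n^{2H-1}D_{nt}$ has the same law as $\I_t^{(0)}(f_{0,n})$ under $\Pb_0$, where $f_{0,n}=n^{2H}f_0(x+n^H\cdot)$. We have $f_{0,n}\to-\mu_1\delta_0'$ in $\Hs^{s_0}$. Indeed, dominated convergence applies on $|\xi|\le n^H$, and the other frequencies contribute $O(n^{3H-1})$ to the squared norm. The result follows from \eqref{eq:momx}.

\medskip\noindent\emph{Case $H=\frac13$.}
Take a Schwartz function $\rho$ with $\hat\rho=1$ near $0$. Then $\|f_0-f_0*\rho\|_{0,\infty}<\infty$, so this part is removed by the factor $(\log n)^{-1/2}$. By \cite[Theorem 1.2]{HLX}, the functional form of the critical case of \cite{JNNP}, every Schwartz function $f$ with $\int f=0$ satisfies
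\[
(\log n)^{-\frac12}n^{-\frac13}\int_0^{nt}f(B_s)\,ds\to(2/\pi)^{\frac14}\Big(\int yf(y)dy\Big)\widetilde W_{\mathcal L_t(0)}
\]
in law in $C(\R_+)$. Apply this to $f=(f_0*\rho)(x+\cdot)$, given $X_0=x$.

\medskip\noindent\emph{Case $H>\frac13$.}
Now $\|f_k\|_{k,\infty}<\infty$ for all $k\in\K$, which gives tightness. Fix $\Lambda\geq1$ and let $D_t^\Lambda=\m[D_t\,|\,\G_\Lambda]$. By \eqref{eq:tail} below, $\m[(D_t^\Lambda)^2]\le t\,\epsilon(\Lambda)$, where $\epsilon(\Lambda)\to0$ as $\Lambda\to\infty$. Using \eqref{eq:avg} and \eqref{eq:dom} as above,
\begin{equation}\label{eq:rem}
\E_x[(D_t^\Lambda)^2]\le Ct^{1-H}\epsilon(\Lambda).
\end{equation}

Let $\mathsf S$ be the unit time shift of $(X_0,W)$. It is the skew product defined by the Gaussian cocycle $B_1$ over the shift of $W$. The base is mixing, and $B_1$ is not a coboundary since $\Var B_n\to\infty$. By \cite[Theorem 0.1]{DL}, such a skew product is conservative and ergodic. As $\m[L_1(0)]=1$, Hopf's ratio ergodic theorem gives
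\begin{equation}\label{eq:hopf}
\frac1{L_n(0)}\sum_{i<n}\Psi\circ\mathsf S^i\to\m[\Psi]\quad\m\text{-a.e.},\qquad\Psi\in L^1(\m).
\end{equation}

Set $\zeta_i=(D-D^\Lambda)_{i,i+1}=\zeta_0\circ\mathsf S^i$. Given $\G_\Lambda$, these variables are centered and $m$-dependent for some $m=m(\Lambda)$. They belong to $L^2(\m)\cap L^4(\m)$ by \eqref{eq:mom}. The density of $X_0$ changes their conditional law only through the noise with $|b|<\Lambda$, which affects finitely many terms.

Apply \eqref{eq:hopf} to the conditional covariances and fourth moments. The conditional variance of $n^{(H-1)/2}\sum_{ns\le i<nt}\zeta_i$ equals
\[
\varsigma_\Lambda^2\,n^{H-1}(L_{nt}(0)-L_{ns}(0))+o_{\Pb}(1),\qquad \varsigma_\Lambda^2=\lim_{n\to\infty}n^{-1}\m\big[(D_n-D^\Lambda_n)^2\big].
\]
The sum of the conditional variances of the normalized terms is tight, and the sum of their conditional fourth moments is $O_{\Pb}(n^{H-1})$. The central limit theorem for $m$-dependent arrays \cite{Or}, applied given $\G_\Lambda$, shows that the finite dimensional distributions of $n^{(H-1)/2}\sum_{i<nt}\zeta_i$ converge to those of $\varsigma_\Lambda\widetilde W_{\mathcal L_t(0)}$.

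Finally, every limit point of $(t^{-1}\m[D_t^2])^{1/2}$ lies within $\epsilon(\Lambda)^{1/2}$ of $\varsigma_\Lambda$. So $\sigma$ exists and $\varsigma_\Lambda\to\sigma$. By \eqref{eq:rem}, letting $\Lambda\to\infty$ concludes the proof. \qed

\section{Technical lemmas}\label{sec:tech}

\begin{proof}[Proof of Lemma \ref{lem:avg}]
The case $k=0$ is clear, and $k=1$ follows from the fundamental theorem of calculus. Let $k\ge2$. By equivalence of laws, \eqref{eq:hermite} holds in probability for the path $y+Z^\delta$, in H\"older norm. It then holds in every $L^p$, because the approximations are polynomials of degree $k$ in the noise. By continuity of the Young integral, the left side of \eqref{eq:avg} is the limit of
\[
\int_s^t\E\big[f(y^\ep_u+Z_u^{\delta,\ep})\He_k(\dot y_u^\ep+\dot Z_u^{\delta,\ep};\Var\dot B_0^\ep)\big]du,
\]
where the superscript $\ep$ denotes mollification. By stationarity, $Z_u^{\delta,\ep}$ and $\dot Z_u^{\delta,\ep}$ are independent, so the expectation factorizes. The second factor is $\He_k(\dot y_u^\ep;\Var\dot Y_0^{\delta,\ep})$. Let $\ep\to0$.
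\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:exist}]
By scaling it suffices to prove \eqref{eq:mom} for $\ell=1$. Let $\delta_j=2^{-j}$ and
\[
F_j(u)=(p_{\delta_j}*f)(Y_u^{\delta_j})\He_k(\dot Y_u^{\delta_j};\sigma_{\delta_j}^2).
\]
By \eqref{eq:avg}, $\int_JF_j\,du=\m[\I_J^{(k)}(f)\,|\,\G_{\delta_j}]$. Therefore
\[
\I_1^{(k)}(f)=\int_0^1F_0\,du+\sum_{j\ge0}\sum_Jd_{j,J},\qquad d_{j,J}=\int_J(F_{j+1}-F_j)\,du,
\]
where $J$ runs over the dyadic intervals of length $\delta_j$ in $[0,1]$. Split these intervals into three classes according to their index modulo $3$. Given $\G_{\delta_j}$, the $d_{j,J}$ of one class are independent and centered. So each class, in lexicographic order, forms a martingale difference sequence. The inequalities of Burkholder, Cauchy--Schwarz and Minkowski give
\begin{equation}\label{eq:burk}
\|\I_1^{(k)}(f)\|^2_{L^p(\m)}\le C\sum_{j\ge0}\delta_j\Big\|\int_0^1F_j^2\,du\Big\|_{L^{p/2}(\m)}.
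\end{equation}

Fix $\delta=\delta_j$. Let $\tilde p$ be the centered Gaussian density with half the variance of $p_\delta$, and put $G=(\tilde p*f)^2$. Then $(p_\delta*f)^2\le\tilde p*G\le\sqrt2\,p_\delta*G$. By Jensen's inequality, it suffices to bound the $m$-th moment, $m=p/2$, of
\[
\sigma_\delta^{2k}\int_0^1G(X_u)\He_k(\nu_u;1)^2\,du,\qquad \nu_u=\dot Y_u^\delta/\sigma_\delta .
\]
Let $u_1<\dots<u_m$, and condition on the vector of increments $B_{u_i}-B_{u_{i-1}}$ being equal to $z$. Each standard Gaussian variable $\nu_{u_i}$ then has variance at most $1$ and mean at most $|\Sigma^{-1/2}z|$ in absolute value. So the density of the increments, weighted by $\prod_i\He_k(\nu_{u_i};1)^2$, is at most $C(\det\Sigma)^{-1/2}$. The variable $X_{u_1}$ is Lebesgue distributed and independent of the noise. Using \eqref{eq:LND} and $H<1$, we obtain
\[
\Big\|\int_0^1F_j^2\,du\Big\|_{L^{p/2}(\m)}\le C\delta^{-2k(1-H)}\|G\|_{L^1}\le C\delta^{-2k(1-H)}\int|\hat f(\xi)|^2e^{-\tau\delta^{2H}\xi^2/2}\,d\xi .
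\]
Since $1-2k(1-H)=-2Hs_k>0$, the sum in \eqref{eq:burk} is at most $C\|f\|_{k,1}^2$. This proves \eqref{eq:mom}.

By Kolmogorov's criterion, $f\mapsto\I^{(k)}(f)$ extends continuously from $\Hs^{s_k}$ to $L^p(\m;C[0,T])$. The limits are CAFs with the stated H\"older regularity. If $g$ vanishes on an open interval, mollification shows that $\I^{(k)}(g)$ is constant while $X$ stays in that interval. This allows the extension to $\Hs^{s_k}_{\loc}$.
\end{proof}

For $p=2$, the same decomposition can be run over the scales $2^i\Lambda$, starting from one that exceeds $t$ and stopping at $\Lambda$. It gives
\begin{equation}\label{eq:tail}
\m\Big[\m\big[\I^{(k)}_t(f)\,\big|\,\G_\Lambda\big]^2\Big]\le Ct\sum_{i\ge0}(2^i\Lambda)^{-2Hs_k}\|p_{2^i\Lambda}*f\|^2_{L^2}.
\end{equation}
If $\|f\|_{k,\infty}<\infty$, the series tends to $0$ as $\Lambda\to\infty$, by dominated convergence in Fourier variables.

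\begin{proof}[Proof of Lemma \ref{lem:CM}]
We use a local reproducing formula of Calder\'on type, as in \cite{Ry}. By scaling, let $\delta=1$. Put $\varphi_a=\psi_a/\int\psi_a$. Integrating the derivative in $a$ of $(1-a^2)\varphi_a*\varphi_a*v$ gives
\[
v=\int_0^1\varphi_a*v_a\,da,\qquad v_a=2a\,\varphi_a*v-2(1-a^2)\,\partial_a(\varphi_a*v).
\]
Since $\psi$ is even, $|v_a|\le Ca\|v\|_{J,1}$. Also, $v_a$ is supported within distance $a$ of $J$. The function $w(b,a)=v_a(b)/\int\psi_a$ represents $v$, and it is bounded by $Ca^{1-H}\|v\|_{J,1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:N}]
(i) Consider first the scales in $(\frac12,1]$. The fields $Z_s$ and $h_s^{(i)}(u)$, for $(s,u)\in[0,1]\times[0,2]$, are $\frac12$-H\"older in $L^2$. So their suprema have Gaussian tails. For the scales in $(2^{-j-1},2^{-j}]$, scaling and a union bound over $C2^j$ time intervals give an expected contribution of at most $C\sqrt{1+j}\,2^{-j(H-\gamma)}$. Summing over $j$ gives the first bound, since by Jensen's inequality removing part of the noise lowers the expectation.

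The tail bound follows from Fernique's theorem. Finally, $N_I$ is a supremum of linear functionals of the noise, each of norm at most $C\E N_I$. This gives the bound on $N_I(w)$.

(ii) The variance of $V_t^\delta$ is bounded above and below. So $|V_t^\delta-x|\le\delta^H$ with probability at least $c\delta^H$, for a fixed $t\in J$. Conditioning on such a value reduces the covariance of the noise and shifts its mean by a vector of bounded norm. The seminorms $[V^\delta]_{J,\delta}$ and $N_I(\delta,1)$ have bounded expectations, so they also have bounded conditional expectations. Markov's inequality concludes.

(iii) By stationarity, $V^\delta_s+V^\delta_t$ and $V^\delta_s-V^\delta_t$ are independent. The first has variance bounded below, because $\psi\ge0$. The scales between $|t-s|/4$ and $|t-s|/2$ contribute at least $c|t-s|^{2H}$ to the variance of the second.
\end{proof}

The last lemma is a standard local form of the Littlewood--Paley description of Sobolev spaces.

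\begin{Lemma}\label{lem:LP}
Let $\varphi$ be a Schwartz function with $\hat\varphi\ne0$ on $\{0<|\xi|\le r\}$ for some $r>0$. Put $\lambda_j=2^{-jH}$ and $\varphi_j=\lambda_j^{-1}\varphi(\cdot/\lambda_j)$. If $g$ is a compactly supported distribution and
\[
\sum_{j\geq0}\lambda_j^{-2s}\|\varphi_j*g\|^2_{L^2(-M,M)}<\infty,
\]
then $g\in\Hs^s_{\loc}(-M,M)$.
\end{Lemma}

\begin{proof}
Take $\vartheta\in C_c^\infty(\{0<|\xi|<r\})$ with $\sum_{j\geq0}\vartheta(\lambda_j\xi)=1$ for large $|\xi|$. Let $\tilde\varphi$ have Fourier transform $\vartheta/\hat\varphi$. Up to a smooth function, $g$ equals
\[
\sum_j\tilde\varphi_j*\big(\one_{(-M,M)}\,\varphi_j*g\big)+\sum_j\tilde\varphi_j*\big(\one_{(-M,M)^c}\,\varphi_j*g\big).
\]
The first sum belongs to $\Hs^s$, because its terms have Fourier supports in annuli with bounded overlap. The second is smooth in $(-M,M)$, because $\tilde\varphi$ decays rapidly and $\|\varphi_j*g\|_\infty\le C\lambda_j^{-C}$.
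\end{proof}

\end{document}
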